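# Diophantine Approximation on Abelian Varieties over Finitely Generated Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faltings's approximation theorem for abelian varieties is proved over all finitely generated extensions of $\mathbb Q$, with Moriwaki's heights. Over these fields we also prove the conjectured gcd and abc inequalities for abelian varieties with no isotrivial factor, and reduce the remaining cases to number fields.

---

Siegel showed that rational points of an elliptic curve cannot approach a fixed point quickly. Faltings extended this to all abelian varieties and all subvarieties, and deduced Lang's conjecture on integral points. In terms of Weil functions, his result reads as follows.

**Theorem 0.1** ([Faltings 1991, Thm. 2]). *Let $A$ be an abelian variety over a number field $k$, let $Z\subsetneq A$ be a closed subscheme, let $v$ be a place of $k$, and let $h$ be an ample height. Then, for each $\epsilon>0$,*
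$$\lambda_{Z,v}(P)\le \epsilon h(P)+O(1)\qquad\text{for all } P\in A(k)\setminus Z .$$

The qualitative consequences of this theorem pass to finitely generated fields $K$ by specialization. The inequality itself can be formulated over $K$ using the heights of [Moriwaki 2000]. In that setting Roth's theorem was proved in [Vojta 2021]. The Vojta–Rémond inequality, which concerns points on a subvariety rather than near it, was extended to such fields in [Jiang 2026]. To our knowledge, the extension of Theorem 0.1 has remained open. It is proved here as Theorem 2.1.

Two stronger inequalities are predicted by Vojta's conjectures. The *gcd inequality* [Silverman 2005] says that, when $Z$ has codimension at least two, the sum of $\lambda_{Z,v}(P)$ over all places is at most $\epsilon h(P)$. The *abc inequality* [Vojta 1998] says that multiple intersections of $P$ with a reduced divisor contribute at most $\epsilon h(P)$. We prove both over $K$ when $A$ has no isotrivial factor. For general $A$ our result is conditional: the inequalities hold provided that they hold, over number fields, for the constant quotients of $A$ (Theorem 2.3). Vojta's conjecture over number fields, which would supply this hypothesis, was recently announced in [OpenAI 2026]. That announcement is not used here.

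For geometric heights over function fields, inequalities of these kinds are studied in [Buium and Voloch 1993], [Buium 1994], and [Gao 2026]. Their counterparts in Nevanlinna theory are in [Yamanoi 2004] and [Noguchi et al. 2008]. Geometric inequalities do not imply the arithmetic ones. They involve neither the archimedean places nor the places of positive residue characteristic. Moreover, they weight a prime divisor by its degree, which does not bound its arithmetic height.

The chief obstacle in Theorem 2.1 lies at the archimedean places. These are the transcendental points of a complex parameter space. Theorem 0.1 applies only at algebraic parameters, with constants that depend on the parameter, and at transcendental parameters its conclusion can fail (Example 2.7). We pass from algebraic parameters to an integral estimate by compactness of plurisubharmonic functions. A similar argument was used in complex dynamics in [Chio and Roeder 2021]. Near the degenerate fibers we use a uniform integrability lemma from [Vojta 2021]. The resulting bounds are ineffective.

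Section 1 fixes notation. Section 2 states the theorems and derives two corollaries, and Section 3 reduces the theorems to estimates along a sequence of points. Sections 4 and 5 prove Theorem 2.1. Section 6 introduces a group of jets. Sections 7 and 8 use it to treat the horizontal and vertical places, and complete the proof of Theorem 2.3.

## §1. Notation and Conventions

### Places and heights

Let $K$ be a finitely generated extension of $\mathbb Q$ of transcendence degree $d$, and let $k$ be the algebraic closure of $\mathbb Q$ in $K$. Fix a big polarization $(B;\mathscr M_1,\dots,\mathscr M_d)$. Thus $B$ is a normal integral scheme, flat and projective over $\mathbb Z$, with function field $K$, and the $\mathscr M_i$ are nef and big smoothly metrized line sheaves. The facts recalled below are in [Moriwaki 2000] and [Vojta 2021, §3].

The set $M_K^\infty$ of archimedean places consists of the points of $B(\mathbb C)$ lying over the generic point of $B$. It carries the finite measure $\mu$ given by the product of the Chern forms of the $\mathscr M_i$.

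The non-archimedean places are the prime divisors $v$ of $B$, with counting measure. For these, $\|\xi\|_v=\exp(-w_v\operatorname{ord}_v\xi)$, where $w_v\ge0$ is the intersection number of the $\mathscr M_i$ on $v$. Such a place is **horizontal** if its residue field has characteristic zero, and **vertical** otherwise.

The height of $\xi\in K$ is $h_K(\xi)=\int\log^+\|\xi\|_v\,d\mu(v)$. The product formula gives
$$\sum_v w_v\max\{0,\operatorname{ord}_v\xi\}\le h_K(\xi)\qquad(\xi\in K^*), \tag{1.1}$$
and in particular, for every prime $p$,
$$\sum_{v\mid p}w_v\le\mu(M_K^\infty)\log p. \tag{1.2}$$

The letter $S$ denotes a set consisting of $M_K^\infty$ and finitely many other places. Every set of places of finite measure is contained in such a set.

### Weil functions

Let $Z$ be a proper closed subscheme of a projective variety $V$ over $K$. Choose a very ample line sheaf $L$, sections $s_i$ generating $\mathscr I_Z\otimes L$, and sections $\phi_j$ generating $L$ that include the $s_i$. Put
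$$\lambda_{Z,v}(P)=-\log\frac{\max_i\|s_i(P)\|_v}{\max_j\|\phi_j(P)\|_v}\ge0. \tag{1.3}$$
A different choice changes this by at most an integrable function of $v$ that vanishes at almost all non-archimedean places. For $P\in V(K)\setminus Z$ let
$$m_S(Z,P)=\int_S\lambda_{Z,v}(P)\,d\mu(v),\qquad N_S(Z,P)=\sum_{v\notin S}\lambda_{Z,v}(P),$$
$$N_S^{(1)}(Z,P)=\sum_{v\notin S}\min\{\lambda_{Z,v}(P),w_v\},\qquad h_Z=m_S(Z,\cdot)+N_S(Z,\cdot).$$
For a divisor, $h_Z$ is the usual height. If $K'/K$ is finite and has the induced polarization, then all four functions are multiplied by $[K':K]$, up to $O(1)$.

Let $\mathscr V$ be a separated model of finite type over an open subset of $B$, and let $\mathscr Z$ be the closure of $Z$. If $P\notin Z$ extends to a section at $v$, then $i_v(Z,P)$ denotes the order at $v$ of the pull-back of $\mathscr I_{\mathscr Z}$. This notation is also used for non-projective $V$. For projective $V$ and such points $P$,
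$$\lambda_{Z,v}(P)=w_v\,i_v(Z,P)+O_v(1), \tag{1.4}$$
and the error term is identically zero for almost all $v$. The model need not be proper, since (1.4) can be checked on the integral points of finitely many affine charts.

### Abelian varieties and generic sequences

Let $A$ be an abelian variety over $K$. The group $A(K)$ is finitely generated. Fix a norm $|\cdot|$ on $A(K)\otimes\mathbb R$. By Moriwaki's canonical height and Northcott theorem, any ample height $h$, for any big polarization, satisfies
$$\max\{1,h(P)\}\asymp 1+|P|^2. \tag{1.5}$$

A **constant quotient** of $A$ is an abelian variety $A_0$ over a number field such that $A_{0,\overline K}$ is a quotient of $A_{\overline K}$. We say that $A$ has **no isotrivial factor** if all its constant quotients are zero.

A sequence of points of a variety is **generic** if each proper closed subset contains only finitely many of its terms. Since $K$ is countable, a diagonal argument shows that the following conditions on a function $f$ are equivalent when $\dim V>0$:

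1. for each $\epsilon>0$, we have $f\le\epsilon h+O(1)$ on the $K$-points outside a proper closed subset of $V$;
2. every generic sequence in $V(K)$ has a subsequence along which $f\le o(h)$.

We use the Mordell–Lang theorem [Faltings 1994], which holds over finitely generated fields, in this form: an irreducible subvariety of $A$ with a dense set of $K$-points is a translate of an abelian subvariety.

## §2. The Main Theorems

**Theorem 2.1.** *Let $A$ be an abelian variety over $K$, let $Z\subsetneq A$ be a closed subscheme, let $h$ be an ample height, and let $\epsilon>0$. Then*
$$m_S(Z,P)\le\epsilon h(P)+O(1)\qquad\text{for all } P\in A(K)\setminus Z.$$

**Definition 2.2.** We say that $A$ has **property (gcd)** if, for every finite extension $K'/K$, every closed subscheme $Z\subseteq A_{K'}$ of codimension at least two, and every $\epsilon>0$, the inequality
$$h_Z(P)\le\epsilon h(P)+O(1)$$
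holds for all $P\in A(K')$ outside a proper closed subset. It has **property (abc)** if the same is true of the inequality
$$h_D(P)\le N_S^{(1)}(D,P)+\epsilon h(P)+O(1)$$
for every reduced effective divisor $D$ on $A_{K'}$.

This definition includes the case of number fields.

**Theorem 2.3.** *Let $A$ be an abelian variety over $K$.*

*(a) If all constant quotients of $A$ have property (gcd), then so does $A$.*

*(b) If all constant quotients of $A$ have properties (gcd) and (abc), then so does $A$.*

*In particular, both properties hold if $A$ has no isotrivial factor.*

**Remark 2.4.** Some hypothesis over number fields is unavoidable, because for constant $A$ the conclusion contains the number field case. The hypothesis of (a) is vacuous if all constant quotients have dimension at most one. Both hypotheses follow from the conjecture of [Vojta 1998] over number fields, applied to blowings-up of the constant quotients.

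The first corollary is Vojta's inequality, with truncated counting function, for varieties of maximal Albanese dimension.

**Corollary 2.5.** *Let $A$ satisfy the hypothesis of Theorem 2.3(b); for example, let $A$ have no isotrivial factor. Let $V$ be a smooth projective variety over $K$, and let $f\colon V\to A$ be a morphism that is generically finite onto its image. Let $D$ be a reduced effective divisor on $V$, let $h$ be an ample height on $V$, and let $\epsilon>0$. Then*
$$h_{K_V+D}(x)\le N_S^{(1)}(D,x)+\epsilon h(x)+O(1)$$
*for all $x\in V(K)$ outside a proper closed subset.*

*Proof.* We work along a generic sequence. By Mordell–Lang, $f(V)$ is a translate of an abelian subvariety. That subvariety is also a quotient of $A$, so it inherits the hypothesis. We may therefore assume that $f$ is surjective. Then $K_V$ is represented by the ramification divisor $R$.

Let $E$ be a prime divisor on $V$, and let $E'=f(E)$. Theorem 2.1 for $E'$ gives $m_S(E,x)=o(h(x))$. If $E'$ has codimension at least two, then (gcd) gives $h_E(x)=o(h(x))$.

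Otherwise $f^*E'\ge eE$ with $e\ge1$, and we can take $e\ge2$ if $E$ occurs in $R$. For almost all $v$ we have $i_v(E',f(x))\ge e\,i_v(E,x)$. By (abc), $N_S-N_S^{(1)}$ is $o(h(x))$ for $E'$, and hence also for $E$. If $e\ge2$, then
$$i_v(E,x)\le\max\{0,i_v(E',f(x))-1\},$$
so $h_E(x)=o(h(x))$.

Summing over the components of $R$ and $D$ gives the result. ∎

For $d=1$ the theorems describe the algebraic parameters at which a section meets a subvariety. For pencils of tori, the heights of individual such parameters are bounded in [Amoroso et al. 2017]. Here we obtain an asymptotic formula for the sum of the heights, but no individual bound.

**Corollary 2.6.** *Assume that $d=1$ and that $A$ has no isotrivial factor. Extend $A$ to an abelian scheme over a nonempty open $U\subseteq B_{\mathbb Q}$, and let $h_{\mathscr M_1}$ be the absolute height on $U(\overline{\mathbb Q})$. Let $D$ be a reduced effective divisor on $A$, and let $Z$ have codimension at least two. Then, along every generic sequence in $A(K)$,*
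$$\sum_{t:\,P(t)\in D_t}h_{\mathscr M_1}(t)=h_D(P)+o(h(P)),\qquad
\sum_{t:\,P(t)\in Z_t}h_{\mathscr M_1}(t)=o(h(P)).$$
*The sums are over $t\in U(\overline{\mathbb Q})$, without multiplicities.*

*Proof.* For horizontal $v$, the weight $w_v$ is the sum of $h_{\mathscr M_1}(t)$ over the algebraic points $t$ of $v$. The two sums are therefore the horizontal parts of $N_S^{(1)}$, up to $O(1)$. The vertical parts are $o(h(P))$ by Proposition 8.2(a). Now apply Theorem 2.3, together with $N_S^{(1)}(D,P)\le h_D(P)$. ∎

**Example 2.7.** Theorem 2.1 does not hold at each archimedean place separately. Let $A$ be a non-isotrivial elliptic curve over $\mathbb Q(t)$, let $P$ have infinite order, and let $Z=\{0\}$. It is well known that the parameters $b$ at which $P(b)$ is torsion are dense in $\mathbb C$. Hence, for each $N$, the set of $b$ with $\lambda_{Z,b}(nP)>n^3$ for some $n\ge N$ is open and dense. By Baire's theorem, some transcendental $b$ lies in all of these sets.

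## §3. Reductions

For $d=0$, Theorem 2.1 is Theorem 0.1 and Theorem 2.3 is a tautology. We assume from now on that $d\ge1$ and $\dim A>0$.

> *In the rest of the paper, $(P_n)$ is a generic sequence in $A(K)$, and $h_n=|P_n|^2$.*

Then $h_n\to\infty$. We may pass to subsequences, and may replace $K$ by finite extensions.

**Proposition 3.1.** *Theorem 2.1 holds provided that, for all $A$, $Z$, and $(P_n)$,*
$$\lambda_{Z,v}(P_n)=o(h_n)\quad\text{for each non-archimedean } v \tag{3.1.1}$$
*and*
$$\int_{M_K^\infty}\lambda_{Z,v}(P_n)\,d\mu(v)=o(h_n). \tag{3.1.2}$$

*Proof.* Suppose that there are points $Q_n\notin Z$ with $m_S(Z,Q_n)>\epsilon h(Q_n)+n$. Choose a closed subset $V$ that is minimal among those containing infinitely many $Q_n$. It is irreducible, has positive dimension, and is not contained in $Z$. The $Q_n$ lying in $V$ form a generic sequence there.

By Mordell–Lang, $V$ is a translate of an abelian subvariety by a $K$-point. Applying (3.1.1) and (3.1.2) to that subvariety, and to the translate of $Z\cap V$, contradicts (1.5). ∎

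For Theorem 2.3, choose a nonempty affine open $B^\circ\subseteq B$, smooth over $\mathbb Z$, over which $A$ extends to an abelian scheme and all points of $A(K)$ extend to sections. This is possible because $A(K)$ is finitely generated. Put
$$N_n^{\rm hor}(Z)=\sum_v w_v\,i_v(Z,P_n),\qquad
E_n^{\rm hor}(D)=\sum_v w_v\max\{0,i_v(D,P_n)-1\},$$
where $v$ runs over the horizontal prime divisors of $B^\circ$. Define $N_n^{\rm ver}$ and $E_n^{\rm ver}$ in the same way using the vertical ones.

Shrinking $B^\circ$ removes finitely many places. Once Theorem 2.1 is known, this changes the four sums by $o(h_n)$. For the same reason, a finite extension of $K$ multiplies each sum by its degree, up to $o(h_n)$.

**Proposition 3.2.** *Assume Theorem 2.1. Then (gcd) follows from the estimate*
$$N_n^{\rm hor}(Z)+N_n^{\rm ver}(Z)=o(h_n)\qquad(\operatorname{codim}Z\ge2). \tag{3.2.1}$$
*Property (abc) follows from (3.2.1) together with*
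$$E_n^{\rm hor}(D)+E_n^{\rm ver}(D)=o(h_n)\qquad(D\text{ a geometrically prime divisor}). \tag{3.2.2}$$
*These estimates are required over all finite extensions of $K$, but only along a subsequence of each generic sequence.*

*Proof.* The places outside $B^\circ$, including the archimedean ones, contribute $o(h_n)$ by Theorem 2.1. This gives the first assertion, and the second for geometrically prime $D$.

In general, extend $K$ so that $D=\sum D_j$ with each $D_j$ geometrically prime. Then use
$$\max\{0,i_v(D,P)-1\}\le\sum_j\max\{0,i_v(D_j,P)-1\}+\sum_{j<j'}i_v(D_j\cap D_{j'},P).\qquad∎$$

## §4. Specialization and the Non-Archimedean Places

Extend $K$ so that all endomorphisms of $A_{\overline K}$ are defined over $K$. Let $U\subseteq B_{\mathbb Q}$ be a nonempty smooth open subset over which $A$ extends to an abelian scheme $\mathscr A$. We take $U$ so small that all points of $A(K)$ and all endomorphisms extend, and that the closure of $Z$ contains no fiber.

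**Definition 4.1.** A point $b\in U(\overline{\mathbb Q})$ is **good** if the map $A(K)\to\mathscr A_b(\overline{\mathbb Q})$ is injective and the map $\operatorname{End}(A)\otimes\mathbb Q\to\operatorname{End}_{\overline{\mathbb Q}}(\mathscr A_b)\otimes\mathbb Q$ is bijective.

**Lemma 4.2.** *Let $p$ be a prime or $\infty$, and fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, where $\overline{\mathbb Q}_\infty=\mathbb C$. Then the good points are dense in $U(\overline{\mathbb Q}_p)$.*

*Proof.* After shrinking $U$, there is an étale map $U\to\mathbb A^d_{\mathbb Q}$. Let $b_0\in U(F)$, with $F/\mathbb Q_p$ finite. Choose a number field $k'$ dense in $F$, and let $U'$ be the component of $U_{k'}$ containing $b_0$.

There is a Hilbert subset of $k'^d$ over which all points of $U'$ are good. For injectivity on points, this is Néron's specialization theorem [Serre 1989, §11.1]. For endomorphisms, it is the argument of [Noot 1995, §1]: over a Hilbert set the $\ell$-adic Galois image equals the generic one, and Faltings's theorem on the Tate conjecture then identifies the endomorphism algebras.

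Hilbert subsets of $k'^d$ are dense in $F^d$ [Serre 1992, §3.5]. The inverse function theorem therefore gives good points arbitrarily near $b_0$. ∎

**Lemma 4.3.** *Let $b$ be good. Then $P_n(b)\notin Z_b$ for all large $n$, and*
$$\lambda_{Z_b,\mathfrak p}(P_n(b))=o(h_n)$$
*for each place $\mathfrak p$ of $\mathbb Q(b)$.*

*Proof.* Suppose that infinitely many $P_n(b)$ lie in $Z_b$. By Mordell–Lang, infinitely many lie in one translate of a proper abelian subvariety of $\mathscr A_b$. Some nonzero endomorphism kills that subvariety, and a nonzero multiple of it lifts to $\theta\in\operatorname{End}(A)$. By injectivity of specialization, $\theta(P_n)$ takes the same value infinitely often. This is impossible for a generic sequence.

The height of $P_n(b)$ is $O(h_n)$, so the second assertion follows from Theorem 0.1. ∎

**Proposition 4.4.** *The estimate (3.1.1) holds.*

*Proof.* Let $v$ be any prime divisor of $B$. The Néron model of $A$ over $\mathscr O_{B,v}$ spreads out to a smooth separated group scheme $\mathscr N$ over a regular affine neighborhood $B'$ of the generic point of $v$. Shrink $B'$ so that the ideal of $v$ is generated by an element $y$, and so that a set of generators of $A(K)$ extends to sections of $\mathscr N$. Then all $P_n$ extend.

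Let $\mathscr Z$ be the closure of $Z$ in $\mathscr N$, and put $m_n=i_v(Z,P_n)$. Since $B'$ is normal,
$$P_n^*\mathscr I_{\mathscr Z}\subseteq(y^{m_n})\qquad\text{on all of } B'. \tag{4.4.1}$$

Shrink $U$ so that $U\subseteq B'\setminus v$ and $\mathscr N|_U=\mathscr A$. Choose a closed point of $v\cap B'$, and let $p$ be its residue characteristic. By flatness of $B'$ over $\mathbb Z$, the points of $B'(\overline{\mathbb Z}_p)$ reducing to this closed point form a nonempty open subset of $B'(\overline{\mathbb Q}_p)$. By Lemma 4.2, this subset contains a good point $b$.

We have $0<|y(b)|_p<1$. Let $\mathfrak p$ be the induced place of $\mathbb Q(b)$. By (4.4.1), and by (1.4) for the fiber at $b$,
$$\lambda_{Z_b,\mathfrak p}(P_n(b))\ge c\,m_n-O(1)$$
with $c>0$ independent of $n$. Lemma 4.3 gives $m_n=o(h_n)$, and (3.1.1) follows from (1.4). ∎

## §5. The Archimedean Places

In (1.3), take $L$ symmetric. Shrink $U$ so that $L$ extends to a symmetric rigidified line sheaf on $\mathscr A$, generated by the $\phi_j$, and so that the $s_i$ define the closure of $Z$. For $P\in A(K)\setminus Z$, formula (1.3) then defines a function
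$$\Lambda_P\colon U(\mathbb C)\to[0,\infty].$$
At a generic point $b$ its value is $\lambda_{Z,b}(P)$. At an algebraic point $b$, it is the value at $P(b)$ of an archimedean Weil function for $Z_b$.

**Lemma 5.1.** *The functions $\Lambda_{P_n}/h_n$ tend to zero in $L^1_{\rm loc}(U(\mathbb C))$.*

*Proof.* Tate's limiting process, applied to $[2]^*L\cong L^{\otimes4}$, gives a metric $\|\cdot\|_{\rm can}$ on $L$. The convergence is uniform over compact subsets of $U(\mathbb C)$, so this metric is continuous.

Let $\sigma,\tau\colon\mathscr A\times_U\mathscr A\to\mathscr A$ be the sum and difference maps. The rigidified isomorphism
$$\sigma^*L\otimes\tau^*L\cong p_1^*L^{\otimes2}\otimes p_2^*L^{\otimes2}$$
is an isometry. Indeed, the logarithm $F$ of its norm satisfies $F\circ[2]=4F$ and is bounded on each fiber.

It follows that the curvature current $\omega(P)$ of $P^*(L,\|\cdot\|_{\rm can})$ satisfies the parallelogram law in $P$. Thus, if $(a_i)$ are the coordinates of $P$ in a basis of $A(K)$ modulo torsion, then
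$$\omega(P)=\sum_{i,j} a_ia_j\,\omega_{ij}.$$
Each $\omega_{ij}$ is a fixed rational linear combination of currents $\omega(Q)$, so it has continuous local potentials.

Let $\Omega\Subset U(\mathbb C)$ be a small coordinate ball. Choose potentials $g_{ij}$ for the $\omega_{ij}$ that are continuous on $\overline\Omega$, and put
$$g_P=\sum_{i,j} a_ia_jg_{ij},\qquad u_P=\log\max_i\|s_i(P)\|_{\rm can}+g_P.$$
If $e$ is a holomorphic frame of $P^*L$ on $\Omega$, then $g_P+\log\|e\|_{\rm can}$ is pluriharmonic. Hence $u_P$ is plurisubharmonic. Comparing the two metrics on $L$ over $\overline\Omega$ gives
$$u_P=g_P-\Lambda_P+O(1), \tag{5.1.1}$$
uniformly in $P$.

It suffices to show that every subsequence of $\Lambda_{P_n}/h_n$ has a further subsequence tending to zero in $L^1_{\rm loc}(\Omega)$. We may assume that $P_n/|P_n|$ converges in $A(K)\otimes\mathbb R$. Then $g_{P_n}/h_n$ converges uniformly to a continuous function $g$.

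Put $u_n=u_{P_n}/h_n$. By (5.1.1), $u_n\le g+o(1)$ uniformly. By Lemma 4.3, $u_n(b)\to g(b)$ at every good point $b\in\Omega$.

We now use the compactness theorem for subharmonic functions [Hörmander 1994, Thms. 3.2.12 and 3.2.13]. The $u_n$ are uniformly bounded above and do not tend locally uniformly to $-\infty$. A subsequence therefore converges in $L^1_{\rm loc}$ to a subharmonic function $u$, and $\limsup u_n\le u$ at every point.

We have $u\le g$ almost everywhere. Also $u\ge g$ at the good points, which are dense by Lemma 4.2. Since $u$ is upper semicontinuous and $g$ is continuous, $u\ge g$ everywhere. Thus $u_n\to g$ in $L^1_{\rm loc}$, and (5.1.1) finishes the proof. ∎

**Proposition 5.2.** *The estimate (3.1.2) holds.*

*Proof.* Let $B'\to B$ be a projective birational morphism with $B'$ normal and generically smooth. Choose an arithmetically ample line sheaf on $B'$ with positive metric, and use $d$ copies of it as a second polarization of $K$. Let $\mu'$ and $h_K'$ be its measure and height. By compactness of $B'(\mathbb C)$, we have $\mu\le C\mu'$ on $M_K^\infty$. We may regard $U$ as open in $B'_{\mathbb Q}$.

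For such a polarization, [Vojta 2021, Lemma 8.8] gives the following. For each $\epsilon>0$ there is an $\eta>0$ such that
$$\int_T\log^+\|\xi\|_v\,d\mu'(v)\le\epsilon\,h_K'(\xi) \tag{5.2.1}$$
for all $\xi\in K$ and all measurable $T\subseteq M_K^\infty$ with $\mu'(T)\le\eta$.

Choose a compact set $\Sigma\subseteq U(\mathbb C)$ such that $T=M_K^\infty\setminus\Sigma$ has $\mu'(T)\le\eta$. For each $n$, choose $i$ with $s_i(P_n)\ne0$, and put $\xi_j=\phi_j(P_n)/s_i(P_n)$. Then
$$\lambda_{Z,v}(P_n)\le\sum_j\log^+\|\xi_j\|_v,$$
and $h_K'(\xi_j)\ll h_n$ by (1.5).

By (5.2.1), the integral over $T$ is $O(\epsilon h_n)$, with a constant independent of $\epsilon$. By Lemma 5.1, the integral over $\Sigma$ is $o(h_n)$. Since $\epsilon$ is arbitrary, (3.1.2) follows. ∎

Propositions 3.1, 4.4, and 5.2 prove Theorem 2.1.

## §6. The Group of Jets

### A derivation of $K$

Extend $K$ so that $\mathscr O_k$ contains elements $\alpha_1,\dots,\alpha_d$ linearly independent over $\mathbb Q$. Choose a transcendence basis $t_1,\dots,t_d$ of $K$, and let
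$$\delta=\sum_i\alpha_it_i\frac{\partial}{\partial t_i}.$$
Shrink $B^\circ$ so that the $t_i$ define an étale map $B^\circ\to\mathbb G^d_{m,\mathscr O_k}$. Then $\delta$ acts on $\mathscr O_{B^\circ}$. The same choices work for any finite extension of $K$.

**Lemma 6.1.** *The field of constants of $\delta$ is $k$. Let $v$ be a prime divisor of $B^\circ$, and let $\xi\in K^*$ have $\operatorname{ord}_v\xi>0$.*

*(a) If $v$ is horizontal, then $\operatorname{ord}_v\delta\xi=\operatorname{ord}_v\xi-1$.*

*(b) If $v$ is vertical, then $\operatorname{ord}_v\delta\xi\ge\operatorname{ord}_v\xi$.*

*Proof.* Suppose that a nonzero Laurent polynomial $f$ over $k$ divides $\delta f$. Comparing Newton polytopes shows that $\delta f=cf$ with $c\in k$. Distinct monomials have distinct eigenvalues under $\delta$, so $f$ is a monomial.

Applying this to numerators and denominators shows that the constants of $k(t_1,\dots,t_d)$ are $k$. The minimal polynomial of a constant of $K$ has constant coefficients, so the same is true of $K$.

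If $v$ is horizontal, then some irreducible Laurent polynomial $f$ is a uniformizer at $v$. Since $f\nmid\delta f$, the element $\delta f$ is a unit at $v$, and (a) follows. If $v$ is vertical, then its residue characteristic $p$ is a uniformizer, and $\delta p=0$ gives (b). ∎

A **differential variety** is a $K$-variety $X$ with a derivation $\partial$ of $\mathscr O_X$ extending $\delta$. A point $x$ with values in a differential extension of $K$ is a **solution** if $(\partial f)(x)=\delta(f(x))$ for all local functions $f$. A closed subscheme is **stable** if $\partial$ preserves its ideal. The closure of a set of solutions in $X(K)$ is stable. So are the reduced irreducible components of a stable subscheme, since the characteristic is zero.

### Jets of rational points

The following construction is due to Buium [1992]. Let $J_l$ be the group scheme whose points in a $K$-algebra $R$ are $A(R[\tau]/(\tau^{l+1}))$, where $K$ acts through $a\mapsto\sum\delta^i(a)\tau^i/i!$. It is an extension of $A$ by a vector group.

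The inverse limit $J_\infty$ carries a derivation $\partial$ extending $\delta$. Its solutions are exactly the jets $j(P)$ of points $P$ of $A$, and $j$ is a homomorphism.

Let $\Gamma=A(K)$; this group is kept fixed under later extensions of $K$. It is dense in $A$, because it contains a generic sequence. Let $G$ be the closure of $j(\Gamma)$ in $J_\infty$, and let $\pi\colon G\to A$ be the projection.

**Lemma 6.2.** *The scheme $G$ is an algebraic group, and is an extension of $A$ by a vector group. It is stable, and its group operations commute with $\partial$. For a suitable embedding of $G$ in projective space,*
$$h(j(P))\ll1+|P|^2\qquad(P\in\Gamma).$$

*Proof.* The closure $G_l$ of the image of $\Gamma$ in $J_l$ is an extension of $A$ by a vector group. The universal vector extension of $A$ maps to $G_l$, and the cokernel is a vector group in which $\Gamma$ has dense image. Hence
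$$\dim G_l\le2\dim A+\operatorname{rank}\Gamma.$$
The maps $G_{l+1}\to G_l$ are surjective, with vector groups as kernels, so they are isomorphisms for large $l$. This proves the first assertion. The second follows from the density of the solutions $j(P)$.

For the height bound, we use the compactification of [Serre 1979]. The affine bundle $G\to A$ is the complement of a divisor $\Delta$ in a projective bundle $\overline G\to A$, and $\Delta+a\pi^*L$ is ample for large $a$. Let $Y$ be the normalization of the closure of the graph of addition in $\overline G^3$.

In local trivializations over $A$, the fiber coordinate of a sum is $u+u'+c$. Here $u$ and $u'$ are the fiber coordinates of the summands, and $c$ is locally regular on $A\times A$. Comparing pole orders shows that $p_1^*\Delta+p_2^*\Delta-p_3^*\Delta$ is effective on $Y$. Its support is disjoint from $G\times G$, so
$$h_\Delta(x+x')\le h_\Delta(x)+h_\Delta(x')+O(1)\qquad(x,x'\in G(K)).$$
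Thus $h_\Delta(j(P))\ll1+|P|$, and (1.5) gives the result. ∎

We shrink $B^\circ$ so that $G$ extends to a group scheme over $B^\circ$ on which $\partial$ acts, and so that all points of $j(\Gamma)$ extend to sections.

Let $A_0$ be an abelian variety over $k$. The first jet space of $A_{0,K}$ is $A_{0,K}\times\operatorname{Lie}A_{0,K}$. A homomorphism $\psi\colon A\to A_{0,K}$ therefore gives a homomorphism
$$\ell_\psi\colon G\to\operatorname{Lie}A_{0,K},$$
the logarithmic derivative. For a solution $x$, we have $\ell_\psi(x)=0$ if and only if $\psi\pi(x)$ is a constant point.

### Stable subvarieties

Let $\mathscr U$ be a differential closure of $K$. Its field of constants is $\overline{\mathbb Q}$. Solutions in $\mathscr U$ are dense in every differential variety [Pierce and Pillay 1998]; in particular, linear differential systems have fundamental matrices over $\mathscr U$. The next proof is the Gauss map argument of [Pillay and Ziegler 2003].

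**Proposition 6.3.** *Let $W\subseteq G$ be a geometrically irreducible stable subvariety, and let $H$ be the identity component of its stabilizer. Let $\psi\colon A\to A'$ be a homomorphism that kills $\pi(H)$.*

*(a) If $A'$ has no isotrivial factor, then $\psi\pi$ is constant on $W$.*

*(b) If $A'=A_{0,K}$ with $A_0$ defined over $k$, then $\ell_\psi$ is constant on $W$.*

*Proof.* Replacing $\psi$ by a nonzero multiple, we may assume that $\psi\pi$ kills the whole stabilizer. We work over $\mathscr U$.

The origin is a solution, so $V_r=\mathscr O_{G,0}/\mathfrak m^r$ is a finite-dimensional differential module. A basis annihilated by $\partial$ gives it a $\overline{\mathbb Q}$-structure. For $x\in W$, let $I_r(x)\subseteq V_r$ be the image of the ideal of $W-x$.

The conditions $I_r(x)=I_r(y)$ define a decreasing sequence of constructible subsets of $W\times W$. Since $W$ is irreducible, their intersection is the closed set where $W-x=W-y$. By compactness of the constructible topology, the sequence is eventually equal to this set. Fix $r$ for which this is so.

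On a dense open subset of $W$, the map $\gamma\colon x\mapsto I_r(x)$ is a morphism to a Grassmannian of $V_r$, and $\psi\pi$ is constant on its fibers. If $x$ is a solution, then $W-x$ is stable. Hence $I_r(x)$ is a differential submodule, and $\gamma(x)$ is a $\overline{\mathbb Q}$-point. The closure of the image of $\gamma$ is therefore $Y_{\mathscr U}$ for some variety $Y$ over $\overline{\mathbb Q}$.

Since the characteristic is zero, $\psi\pi|_W$ factors through a rational map on $Y_{\mathscr U}$. By the Albanese property,
$$\psi\pi|_W=a+\theta\circ\operatorname{alb}\circ\gamma$$
for a point $a\in A'(\mathscr U)$ and a homomorphism $\theta\colon\operatorname{Alb}(Y)_{\mathscr U}\to A'_{\mathscr U}$.

Homomorphisms of abelian varieties are unchanged by extension of algebraically closed fields. In case (a), this gives $\theta=0$. In case (b), it shows that $\theta$ is defined over $\overline{\mathbb Q}$. Then $\psi\pi(x)-a$ is a constant point for a dense set of solutions $x\in W$, so $\ell_\psi$ is constant on $W$. ∎

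Let $Z\subsetneq A$ be a closed subscheme. Define ideals on $G$ by
$$I_0=\mathscr I_Z\mathscr O_G,\qquad I_{r+1}=I_r+\mathscr O_G\,\partial I_r.$$
The chain becomes stationary at some $I_l$. This ideal defines a stable subscheme $Z_\infty\subseteq\pi^{-1}(Z)$.

**Lemma 6.4.** *After shrinking $B^\circ$, the following hold for all $P\in\Gamma\setminus Z$ and all prime divisors $v$ of $B^\circ$.*

*(a) If $v$ is horizontal, then $i_v(Z,P)\le l$.*

*(b) If $v$ is vertical, then $i_v(Z,P)=i_v(Z_\infty,j(P))$.*

*Proof.* Shrink $B^\circ$ so that the construction of $Z_\infty$ is valid on the model. The pull-back of the ideal of $Z_\infty$ to $\mathscr O_{B,v}$ is generated by the elements $\delta^r(f(P))$, where $r\le l$ and $f$ runs over local equations of $Z$. This ideal is nonzero and is preserved by $\delta$.

For horizontal $v$, Lemma 6.1(a) shows that it is the unit ideal, and (a) follows. Part (b) follows from Lemma 6.1(b). ∎

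## §7. The Horizontal Places

By Lemma 6.4(a), multiplicities at horizontal places are bounded, so it suffices to count the places themselves. We do this with an auxiliary function that vanishes to high order along $\partial$, as in [Yamanoi 2004] and [Noguchi et al. 2008].

**Lemma 7.1.** *Let $X$ be a differential variety with a model $\mathscr X$ over $B^\circ$. Let $(x_n)$ be a generic sequence of solutions in $X(K)$, all extending to sections of $\mathscr X$. Assume that $h_K(y(x_n))\ll h_n$ for each rational function $y$ on $X$.*

*For a proper closed subset $T\subsetneq X$, let $\nu_n(T)$ be the sum of $w_v$ over the horizontal prime divisors $v$ of $B^\circ$ at which $x_n$ reduces into the closure $\mathscr T$ of $T$. If $T$ is stable, or has codimension at least two, then $\nu_n(T)=o(h_n)$.*

*Proof.* Shrinking $B^\circ$ changes $\nu_n(T)$ by $O(1)$. If $T$ is stable, then after shrinking $B^\circ$ its ideal pulls back to a nonzero ideal of $\mathscr O_{B,v}$ preserved by $\delta$, for all large $n$. By Lemma 6.1(a), this is the unit ideal.

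Now let $\operatorname{codim}T\ge2$. We use noetherian induction, and may assume that $T$ is irreducible. Choose an affine open $\mathscr X'\subseteq\mathscr X$ that meets $T$. By the inductive hypothesis, it suffices to count the places at which $x_n$ reduces into $\mathscr T\cap\mathscr X'$.

Let $R=K[y_1,\dots,y_m]$ be the coordinate ring of the generic fiber of $\mathscr X'$, filtered by degree. Let $I\subseteq R$ be the ideal of $T$, and let $e=\dim X$. The derivation $\partial$ increases degrees by at most a constant $c\ge0$.

Fix a positive integer $q$. For $F\in R_{\le N}$, impose the conditions
$$\partial^rF\in I\qquad(0\le r<qN). \tag{7.1.1}$$
On the subspace where the first $r$ conditions hold, the map $F\mapsto\partial^rF\bmod I$ is $K$-linear, by Leibniz's rule. Its image lies in $(R/I)_{\le N+cqN}$, which has dimension $O_q(N^{e-2})$.

Thus (7.1.1) defines a subspace of codimension $O_q(N^{e-1})$. Since $\dim R_{\le N}\gg N^e$, it has a nonzero element $F$ for some $N$. Fix $N$ and $F$, and shrink $B^\circ$ so that (7.1.1) holds on the model.

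For large $n$, the element $\xi_n=F(x_n)$ is nonzero. At each place being counted, $\delta^r\xi_n$ has positive order for all $r<qN$. By Lemma 6.1(a), this forces $\operatorname{ord}_v\xi_n\ge qN$. On the other hand,
$$h_K(\xi_n)\le N\sum_ih_K(y_i(x_n))+O(1)\le CNh_n+O(1),$$
where $C$ does not depend on $q$ or $N$.

By (1.1), the sum of $w_v$ over these places is at most $Ch_n/q+O(1)$. Since $q$ is arbitrary, the lemma follows. ∎

The next proposition needs no hypothesis on the constant quotients.

**Proposition 7.2.** *After passing to a subsequence, the following hold.*

*(a) If $Z\subseteq A$ has codimension at least two, then $N_n^{\rm hor}(Z)=o(h_n)$.*

*(b) If $D$ is a geometrically prime divisor, then $E_n^{\rm hor}(D)=o(h_n)$.*

*Proof.* Pass to a subsequence so that $x_n=j(P_n)$ is generic in an irreducible closed subvariety $X\subseteq G$. Then $X$ is stable, is geometrically irreducible, and dominates $A$. Lemma 7.1 applies to $X$, by Lemma 6.2.

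Let $H$ be the identity component of the stabilizer of $X$, and let $\psi\colon A\to A'=A/\pi(H)$ be the quotient map. Since $X$ dominates $A'$, Proposition 6.3(a) shows that every simple factor of $A'_{\overline K}$ descends to $\overline{\mathbb Q}$. In characteristic zero, an abelian variety isogenous to a constant one is constant. So, after extending $K$, we have $A'=A_{0,K}$ with $A_0$ defined over $k$.

By Proposition 6.3(b), the points
$$c_n=\psi(P_n)-\psi(P_1)$$
lie in $A_0(k)$. They form a generic sequence of solutions for the derivation $1\otimes\delta$ on $A'$, so Lemma 7.1 applies to them too. In particular:

> (7.2.1) If $T\subseteq X$ is closed and $\psi\pi(T)$ lies in a closed subset of $A'$ of codimension at least two, then $\nu_n(T)=o(h_n)$.

The open subset of $X$ on which $\pi|_X$ is smooth is dense and $H$-invariant. Since $H$ is connected, each component of its complement is $H$-invariant. Therefore:

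> (7.2.2) If a prime divisor $E\subseteq X$ is not $H$-invariant, then $\pi|_X$ is smooth at the generic point of $E$.

(a) By Lemma 6.4(a), it suffices to show that $\nu_n(E)=o(h_n)$ for each component $E$ of $X\cap\pi^{-1}(Z)$. If $E$ has codimension at least two in $X$, this is Lemma 7.1.

Suppose that $E$ is a divisor. Its image in $A$ has codimension at least two, so $\pi|_X$ is not flat at its generic point. By (7.2.2), $E$ is $H$-invariant. Then $\pi(E)$ is a union of fibers of $\psi$ contained in $Z$, so (7.2.1) applies.

(b) By Lemma 6.4(a), it suffices to bound the sum of $w_v$ over the horizontal $v$ with $i_v(D,P_n)\ge2$.

Assume first that $D$ is not invariant under $\pi(H)$. Let $T\subseteq X$ be defined locally by $f=\partial f=0$, where $f$ is the pull-back of an equation of $D$. After shrinking $B^\circ$, the point $x_n$ reduces into $\mathscr T$ at each place in question. By Lemma 7.1, only the components $E$ of $T$ of codimension one need to be considered.

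If $E$ is $H$-invariant, then the closure of $\pi(E)$ is invariant under $\pi(H)$. It is therefore a proper closed subset of $D$, and (7.2.1) applies. If $E$ is not $H$-invariant, then $f$ is a uniformizer at its generic point, by (7.2.2). Since $\partial f$ vanishes on $E$, the divisor $E$ is stable, and Lemma 7.1 applies.

Now assume that $D$ is invariant under $\pi(H)$. Then $D=\psi^*(D'+\psi(P_1))$ for a prime divisor $D'$ on $A'$, and $i_v(D,P_n)=i_v(D',c_n)$ after shrinking $B^\circ$. Let $f$ be a local equation of $D'$. The set $f=\partial f=0$ either has codimension at least two in $A'$, or equals $D'$, in which case it is stable. Lemma 7.1 for $(c_n)$ covers both cases. ∎

## §8. The Vertical Places, and End of the Proof

We first need a variant of Néron's specialization theorem.

**Lemma 8.1.** *Let $A_1$ be an abelian variety over $K$ with no isotrivial factor. Then reduction is injective on $A_1(K)$ at all but finitely many vertical places.*

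*Proof.* We may extend $K$, so assume that $A_1[2]\subseteq A_1(K)$. The group $A_1(K\overline{\mathbb Q})$ is finitely generated [Lang and Néron 1959]. After an extension of constants, we may therefore assume that it equals $A_1(K)$.

Choose a representative $Q$ of each of the finitely many nonzero classes in $A_1(K)/2A_1(K)$. The Kummer class of $Q$ in $(K^*/K^{*2})^{2\dim A_1}$ has a component $f$ that is not a square in $K\overline{\mathbb Q}$. The double cover $y^2=f$ is then geometrically irreducible over $k$. By the Bertini–Noether theorem, it stays irreducible modulo almost all primes.

Thus, for almost all vertical $v$, no such $Q$ becomes divisible by $2$ over the residue field at $v$. For almost all $v$, reduction is also injective on the finite torsion subgroup of $A_1(K)$, and bijective on $2$-torsion.

For such $v$, the kernel $\Gamma_v$ of reduction is finitely generated and torsion-free. If $P\in\Gamma_v$, then $P=2P'$ with $P'\in A_1(K)$. The reduction of $P'$ is $2$-torsion, so we can adjust $P'$ by a $2$-torsion point to make it lie in $\Gamma_v$. Hence $\Gamma_v=2\Gamma_v$, and so $\Gamma_v=0$. ∎

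**Proposition 8.2.** *Let $Z\subsetneq A$ be a closed subscheme. After passing to a subsequence, the following hold.*

*(a) If $A$ has no isotrivial factor, then $N_n^{\rm ver}(Z)=o(h_n)$.*

*(b) If $\operatorname{codim}Z\ge2$ and the constant quotients of $A$ have property (gcd), then $N_n^{\rm ver}(Z)=o(h_n)$.*

*(c) If $Z$ is a geometrically prime divisor and the constant quotients have properties (gcd) and (abc), then $E_n^{\rm ver}(Z)=o(h_n)$.*

*Proof.* Extend $K$ so that the reduced components $W$ of $Z_\infty$ are geometrically irreducible. Put
$$M_n(W)=\sum_{v}w_v\,i_v(W,j(P_n)),$$
where $v$ runs over the vertical prime divisors of $B^\circ$. The ideal of $Z_\infty$ contains a power of the product of the ideals of the $W$. After shrinking $B^\circ$, Lemma 6.4(b) therefore gives
$$N_n^{\rm ver}(Z)\ll\sum_WM_n(W). \tag{8.2.1}$$

Fix $W$, and let $H$ be the identity component of its stabilizer. Since $\pi(W)\subseteq Z$, the quotient $A/\pi(H)$ is nonzero. After extending $K$ and passing to a subsequence, one of three cases occurs. In each case we shrink $B^\circ$ as needed, independently of $n$.

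*Case 1: $A/\pi(H)$ has a nonzero quotient $A_1$ with no isotrivial factor.* Let $\psi\colon A\to A_1$ be the quotient map. By Proposition 6.3(a), $\psi\pi(W)$ is a single point $a\in A_1(K)$. For large $n$ we have $\psi(P_n)\ne a$. By Lemma 8.1, these two points have distinct reductions at all vertical places of $B^\circ$. Thus $M_n(W)=0$.

In the remaining cases, $A/\pi(H)=A_{0,K}$ with $A_0$ defined over $k$. Let $\psi\colon A\to A_{0,K}$ be the quotient map. By Proposition 6.3(b), $\ell_\psi(W)$ is a single point $u$.

*Case 2: $\ell_\psi(j(P_n))\ne u$ for all $n$.* Some coordinate $\xi_n$ of $\ell_\psi(j(P_n))-u$ is nonzero. It is the value of a regular function vanishing on $W$, so $M_n(W)\le h_K(\xi_n)$ by (1.1). Since $\ell_\psi\circ j$ is a homomorphism, $\xi_n$ is a linear combination of fixed elements of $K$ with integer coefficients of size $O(|P_n|)$. Hence $M_n(W)=O(\log h_n)$.

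*Case 3: $\ell_\psi(j(P_n))=u$ for all $n$.* The points $c_n=\psi(P_n)-\psi(P_1)$ then form a generic sequence in $A_0(k)$, with heights $O(h_n)$. Let $V$ be the closure of $\psi\pi(W)-\psi(P_1)$. The solutions in $W(\mathscr U)$ give a dense set of $\overline{\mathbb Q}$-points of $V$. So $V$ is defined over both $\overline{\mathbb Q}$ and $K$, and hence over $k$. Since $W$ is $H$-invariant,
$$\psi^{-1}(V+\psi(P_1))=\overline{\pi(W)}\subseteq Z. \tag{8.2.2}$$

If $v$ lies over the prime $\mathfrak p$ of $k$, then $i_v(V,c_n)=i_{\mathfrak p}(V,c_n)$, because $B^\circ$ is smooth over $\mathscr O_k$. By (1.2),
$$M_n(W)\ll\sum_{\mathfrak p}i_{\mathfrak p}(V,c_n)\log N\mathfrak p. \tag{8.2.3}$$
If $V$ has codimension at least two and $A_0$ has property (gcd), then the right-hand side is $o(h_n)$.

We can now prove the three assertions. In (a), only Case 1 occurs. In (b), each $V$ arising in Case 3 has codimension at least two, by (8.2.2). Both assertions therefore follow from (8.2.1).

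The same argument proves (c), unless some $V$ arising in Case 3 is a divisor. In that event (8.2.2) is an equality, and it is an equality of schemes because $\psi$ is smooth. Hence $i_v(Z,P_n)=i_{\mathfrak p}(V,c_n)$, and (1.2) gives
$$E_n^{\rm ver}(Z)\ll\sum_{\mathfrak p}\max\{0,i_{\mathfrak p}(V,c_n)-1\}\log N\mathfrak p.$$
This is $o(h_n)$ by property (abc) for $A_0$. ∎

*Proof of Theorem 2.3.* The hypotheses are unchanged by finite extensions of $K$. Under the hypothesis of (a), Propositions 7.2(a) and 8.2(b) give (3.2.1). Under the hypothesis of (b), Propositions 7.2(b) and 8.2(c) also give (3.2.2). The theorem now follows from Proposition 3.2. ∎

## References

**Amoroso, F.; Masser, D.; and Zannier, U.**
2017. Bounded height in pencils of finitely generated subgroups. *Duke Math. J.* 166, 2599–2642.

**Buium, A.**
1992. Intersections in jet spaces and a conjecture of S. Lang. *Ann. of Math.* 136, 557–567.
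1994. The abc theorem for abelian varieties. *Internat. Math. Res. Notices*, 219–233.

**Buium, A. and Voloch, J. F.**
1993. Integral points of abelian varieties over function fields of characteristic zero. *Math. Ann.* 297, 303–307.

**Chio, I. and Roeder, R.**
2021. Chromatic zeros on hierarchical lattices and equidistribution on parameter space. *Ann. Inst. Henri Poincaré D* 8, 491–536.

**Faltings, G.**
1991. Diophantine approximation on abelian varieties. *Ann. of Math.* 133, 549–576.
1994. The general case of S. Lang's conjecture. In: *Barsotti Symposium in Algebraic Geometry*, Academic Press, 175–182.

**Gao, G.**
2026. GCD and ABC inequalities for abelian varieties over function fields. arXiv:2610.20379.

**Hörmander, L.**
1994. *Notions of Convexity*. Birkhäuser.

**Jiang, N.**
2026. A generalized Vojta–Rémond inequality over adelic curves. arXiv:2611.14123.

**Lang, S. and Néron, A.**
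1959. Rational points of abelian varieties over function fields. *Amer. J. Math.* 81, 95–118.

**Moriwaki, A.**
2000. Arithmetic height functions over finitely generated fields. *Invent. Math.* 140, 101–142.

**Noguchi, J.; Winkelmann, J.; and Yamanoi, K.**
2008. The second main theorem for holomorphic curves into semi-abelian varieties II. *Forum Math.* 20, 469–503.

**Noot, R.**
1995. Abelian varieties—Galois representation and properties of ordinary reduction. *Compositio Math.* 97, 161–171.

**OpenAI**
2026. Vojta's conjecture and strong Bombieri–Lang. Preprint, 11 December 2026.

**Pierce, D. and Pillay, A.**
1998. A note on the axioms for differentially closed fields of characteristic zero. *J. Algebra* 204, 108–115.

**Pillay, A. and Ziegler, M.**
2003. Jet spaces of varieties over differential and difference fields. *Selecta Math.* 9, 579–599.

**Serre, J.-P.**
1979. Quelques propriétés des groupes algébriques commutatifs. *Astérisque* 69–70, 191–202.
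1989. *Lectures on the Mordell–Weil Theorem*. Vieweg.
1992. *Topics in Galois Theory*. Jones and Bartlett.

**Silverman, J. H.**
2005. Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups. *Monatsh. Math.* 145, 333–350.

**Vojta, P.**
1998. A more general abc conjecture. *Internat. Math. Res. Notices*, 1103–1116.
2021. Roth's theorem over arithmetic function fields. *Algebra Number Theory* 15, 1943–2017.

**Yamanoi, K.**
2004. Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties. *Forum Math.* 16, 749–788.
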